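\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{definition}{Definition}
\renewcommand{\thedefinition}{}
\newcommand\pf{\noindent{\rm Proof.\ \ }}
\newcommand\eop{{\hfill $\Box$ \vskip 2ex}}
\newcommand\PP{\mathbb{P}}
\newcommand\CC{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\eps{\epsilon}
\newcommand\sd{\mathbin{\triangle}}
\DeclareMathOperator\fpr{fpr}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\tr{tr}

\begin{document}
\title{Primitive Monodromy Groups in Higher Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an analogue of the Guralnick--Thompson conjecture in every dimension. For each $n$, only finitely many simple groups, other than cyclic and alternating groups, are composition factors of monodromy groups of indecomposable endomorphisms of $\PP^n$. In large degree the monodromy group is either affine with bounded point stabilizer, or a subgroup of $S_\ell\wr S_t$ containing $A_\ell^t$ and acting on $t$-tuples of $k$-sets with $kt$ bounded. The same holds for polarized covers of any smooth projective variety by varieties of bounded degree.
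\end{abstract}

\section*{Introduction}

Let $\phi:X\to Y$ be a finite surjective morphism of degree $N$ between smooth connected complex projective varieties. Away from a divisor $\Delta\subset Y$ it is a covering map. The permutation group $G$ that $\pi_1(Y\setminus\Delta)$ induces on a fibre $\Omega$ is the {\it monodromy group} of $\phi$. It is transitive. It is primitive exactly when $\phi$ is {\it indecomposable}, that is, when no field lies strictly between $\CC(Y)$ and $\CC(X)$.

If $X$ is a curve of fixed genus, then few primitive groups occur. Guralnick and Thompson \cite{GT} conjectured that, apart from cyclic and alternating groups, only finitely many composition factors are possible. Frohardt and Magaard \cite{FM} completed the proof, after work of many authors including Guralnick and Neubauer \cite{GN}, Liebeck and Saxl \cite{LSa}, and Liebeck and Shalev \cite{LSh}. The theorem has since been refined in two directions. Frohardt, Guralnick and Magaard \cite{FGM} showed that a classical group acting on points with genus at most two has degree at most $10^4$. Neftin and Zieve \cite{NZ1,NZ2} listed the primitive groups of fixed genus and large degree. These are affine groups with a point stabilizer of order at most $6$, and groups with socle $A_\ell^t$ acting on $t$-tuples of $k$-sets with $kt\le2$.

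A cover of genus zero is an endomorphism of $\PP^1$, so it is natural to ask which groups arise from endomorphisms of $\PP^n$. Two extreme cases are understood. Esterov \cite{Es} studied the monodromy of polynomial systems with general coefficients. For Galois covers, Prokhorov and Shramov \cite{PS}, together with Birkar \cite{Bi}, proved that a finite group of birational transformations of $\PP^n$ has an abelian normal subgroup of bounded index. We know of no earlier restriction on the primitive monodromy groups of arbitrary endomorphisms of $\PP^n$ that is comparable to the theorem for curves.

The methods used for curves do not carry over. They show that, for most groups, the indices of a generating tuple with product $1$ add up to more than $(2+\eps)N$. If we restrict an endomorphism of $\PP^n$ to the preimage of a line, the indices add up to about $(n+1)N$. Already for $n=2$ this leaves room for every group with two generators.

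Our main result, Theorem~\ref{main}, shows that the list of Neftin and Zieve nevertheless keeps its shape in all dimensions. Only the constants $6$ and $2$ change. The case $n=1$ gives a new proof of the Guralnick--Thompson conjecture, which needs neither Scott's inequality nor a study of signatures.

The Riemann--Hurwitz formula is used only to bound the degree of $\Delta$. Its main role is taken over by a growth estimate: if we lift two random loops of length at most $R$, starting on the same random sheet, then they end on the same sheet with probability at least $\eps R^{-2n}$. We deduce this from the fact that $X$ carries linear systems of small degree with many sections. We then determine the primitive groups that admit such an estimate. If fixed point ratios are small, Gromov's theorem applies. If some short word has many fixed points, we use its conjugates to make too many short words that act differently.

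Several ideas are borrowed. Bounding eigenvalues by balanced maps to projective space is due to Bourguignon, Li and Yau \cite{BLY}, following Hersch and Li--Yau. Such bounds were applied to the gonality of covers by Abramovich \cite{Ab} and by Ellenberg, Hall and Kowalski \cite{EHK}. Lemma~\ref{linear} uses a linear form of the separation argument of \cite{BBMN}, and Lemma~\ref{diameter} adapts an argument of Babai, Beals and Seress \cite{BBS}. The classification of finite simple groups is used throughout Sections 2 and 4.

Our constants are not explicit, so we add nothing to the lists in small degree sought in \cite{FGM}. Also, for $n\ge2$ we do not bound the composition factors of all {\it decomposable} covers, because the intermediate varieties may be singular and of unbounded degree.

\section{Statement of Results}

Varieties are complex and irreducible. Fix a smooth projective variety $Y$ of dimension $n\ge1$, a very ample divisor $B$ on $Y$, and a positive integer $e$.

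\begin{definition}
A {\em polarized cover} is a finite surjective morphism $\phi:X\to Y$, where $X$ is smooth and has a very ample divisor $H$ such that $H^n\le e$ and $\phi^*B$ is numerically equivalent to $dH$ for some rational number $d$.
\end{definition}

\begin{definition}
A {\em Cameron group} with parameters $(\ell,k,t)$ is a primitive group $G$ with $A_\ell^t\le G\le S_\ell\wr S_t$, acting on the $t$-tuples of $k$-subsets of $\{1,\dots,\ell\}$. Here $\ell\ge5$, $1\le k\le\ell/2$ and $t\ge1$.
\end{definition}

\begin{thm}\label{main}
There is a constant $c=c(Y,B,e)$ with the following property. If $G$ is the monodromy group of an indecomposable polarized cover of degree $N>c$, then one of the following holds.
\begin{enumerate}
\item $G$ is affine, and a point stabilizer has order at most $c$.
\item $G$ is a Cameron group with $kt\le c$.
\end{enumerate}
\end{thm}

\begin{cor}\label{factors}
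Apart from cyclic and alternating groups, only finitely many simple groups are composition factors of monodromy groups of indecomposable polarized covers.
\end{cor}

Each of the following families consists of polarized covers for a single choice of $(Y,B,e)$:
\begin{itemize}
\item all nonconstant endomorphisms of $\PP^n$;
\item all finite surjective morphisms to $Y$ from a fixed smooth variety of Picard number one;
\item all endomorphisms of $Y$ with $\phi^*B\equiv dB$ for some $d>0$;
\item all covers of $\PP^1$ by curves of genus at most $g$.
\end{itemize}

Both conclusions of Theorem~\ref{main} occur for every $\PP^n$. An isogeny of elliptic curves of prime degree $p\nmid n+1$ induces a map between the linear systems $|(n+1)O|\cong\PP^n$, and its monodromy group is $\F_p^n\rtimes S_{n+1}$. The $n$th symmetric power of a rational function with group $S_\ell$ has group $S_\ell\wr S_n$.

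The theorem is false for rational maps. Multiplication by an odd prime $p$ on the Legendre curve $y^2=x(x-1)(x-\lambda)$ induces a rational self-map of the $(\lambda,x)$-plane, and its monodromy group is the primitive group $\F_p^2\rtimes SL_2(p)$.

\medskip
We write $\fpr(g)$ for the proportion of points fixed by a permutation $g$. Groups act on the right.

\begin{definition}
Let $\Gamma$ be a group with a finite symmetric generating set $S$. An action of $\Gamma$ on a finite set satisfies {\em Collision Condition $(\eps,D)$} if
$$\sum_{g,h}\nu(g)\nu(h)\fpr(gh^{-1})\ \ge\ \eps R^{-D}$$
for every $R\ge1$ and every probability measure $\nu$ on the elements of $\Gamma$ of length at most $R$.
\end{definition}

Theorem~\ref{main} is obtained from the next three results. In them $\Delta$ is the reduced branch divisor, and $\deg\Delta=\Delta\cdot B^{n-1}$.

\begin{thm}\label{branch}
There is a constant $r=r(Y,B,e)$ such that, for every indecomposable polarized cover, either $\deg\Delta\le r$ or the monodromy group is a Cameron group with $kt\le r$.
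\end{thm}

\begin{thm}\label{collision}
For each $r$ there are $\eps>0$ and finitely many pairs $(\Gamma,S)$ with the following property. The monodromy group of every polarized cover with $\deg\Delta\le r$ is the image of an action of one of the groups $\Gamma$ that satisfies Collision Condition $(\eps,2n)$.
\end{thm}

\begin{thm}\label{groups}
Given $\Gamma$, $S$ and $\eps,D>0$, there is a constant $c$ with the following property. If a primitive action of $\Gamma$ of degree $N>c$ satisfies Collision Condition $(\eps,D)$, then its image $G$ satisfies one of the two conclusions of Theorem~\ref{main}.
\end{thm}

Applying these three theorems in turn gives Theorem~\ref{main}, and Corollary~\ref{factors} follows at once. They are proved in Sections 2, 3 and 4.

\section{Proof of Theorem~\ref{branch}}

\subsection{Notation and preliminary results}

In this section and the next, $C$ denotes a positive constant that depends only on $(Y,B,e)$, and on $r$ in Section 3. It may change from line to line.

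Let $\phi$ be a polarized cover of degree $N$ and put $A=\phi^*B$. Since $NB^n=d^nH^n$, we have
\begin{equation}\label{Nd}
C^{-1}N\le d^n\le CN.
\end{equation}
A general curve section of $X$ has degree at most $e$, so its genus is at most $(e-1)(e-2)/2$. By adjunction $K_X\cdot H^{n-1}\le e^2$, and hence
\begin{equation}\label{canonical}
K_X\cdot A^{n-1}\le e^2d^{n-1}\le CN.
\end{equation}

Let $\Delta_i$ be the components of $\Delta$, and let $\sigma_i\in G$ be the image of a small loop around $\Delta_i$. Write $\Ind(\sigma_i)$ for $N$ minus the number of cycles of $\sigma_i$. The ramification divisor has class $K_X-\phi^*K_Y$ and pushes forward to $\sum\Ind(\sigma_i)\Delta_i$. So (\ref{canonical}) gives
\begin{equation}\label{RH}
\sum_i\Ind(\sigma_i)\deg\Delta_i=(K_X-\phi^*K_Y)\cdot A^{n-1}\le CN.
\end{equation}

\begin{fact}[Liebeck--Saxl \cite{LSa}]\label{LS}
Let $G$ be a primitive group and $1\ne g\in G$.
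\begin{enumerate}
\item If $G$ is not a Cameron group, then $\fpr(g)\le2/3$.
\item If $G$ is almost simple of Lie type over $\F_q$, then $\fpr(g)=O(q^{-1/2})$, with an absolute implied constant.
\end{enumerate}
\end{fact}

\begin{fact}\label{poly}
If a Cameron group has degree at most $a(t\ell)^a$, then $kt$ is bounded in terms of $a$.
\end{fact}

\pf
We may take $a$ to be an integer. The degree is $\binom\ell k^t\ge\ell^t$ and $\ell\ge5$, so $t$ is bounded. If $k>a$, then $\binom{\ell}{a+1}\le a(t\ell)^a$. This bounds $\ell$, and hence $k$.
\eop

\subsection{Completion of the proof}

If $\fpr(\sigma_i)\le2/3$ for all $i$, then $\Ind(\sigma_i)\ge N/6$, and (\ref{RH}) bounds $\deg\Delta$. By Facts~\ref{LS} and~\ref{poly}, it remains to prove the following.

\begin{prop}
Suppose that $G$ is a Cameron group and that $\fpr(\sigma_i)>2/3$ for some $i$. Then $N\le C(t\ell)^{10n}$.
\end{prop}

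\pf
Call two points of $\Omega$ adjacent if one is obtained from the other by changing one element in one of the $t$ subsets. This gives a connected $G$-invariant graph of valency $\delta=tk(\ell-k)\le(t\ell)^2$ and diameter at most $t\ell$.

Put $\sigma=\sigma_i$. An element that permutes the $t$ coordinates nontrivially fixes at most $N/5$ points, so $\sigma\in S_\ell^t$. Some component of $\sigma$ sends a letter $x$ to a letter $y\ne x$. It moves every $k$-set that contains $x$ but not $y$, and these make up at least $1/\ell$ of all $k$-sets. Thus $N/\ell\le|\supp\sigma|<N/3$.

In a connected vertex-transitive graph of diameter $m$, a set $Z$ of at most half the vertices has at least $|Z|/2m$ neighbours outside $Z$ \cite{BS}. So at least $N/(2t\ell^2\delta)$ points of $\supp\sigma$ are adjacent to a fixed point of $\sigma$. The $\sigma$-cycle of such a point consists of neighbours of that fixed point. It therefore has length at most $\delta$, and any two of its points are at distance at most $2$. We call these cycles {\it tight}. There are at least $N/2(t\ell)^6$ of them.

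Let $W\subset X\times X$ be the closure of the set of pairs that lie in a common unramified fibre and are at distance $1$ or $2$ in the graph. It has pure dimension $n$, it does not contain the diagonal, and its first projection has degree at most $\delta^2$. The two pullbacks of $H$ to $W$ are numerically equivalent, since each is equivalent to $1/d$ times the pullback of $B$. So in the Segre embedding $W$ has degree at most $2^n\delta^2e$. The diagonal has degree at most $2^ne$.

Let $E\subset X$ be the union of the $(n-1)$-dimensional components of the intersection of $W$ with the diagonal. The degrees of all components of an intersection add up to at most the product of the two degrees \cite[Example 12.3.1]{Fu}. Hence $E\cdot H^{n-1}\le C(t\ell)^4$.

The points $x$ over a general point of $\Delta_i$ correspond to the cycles of $\sigma$, and the sheets in a cycle come together at $x$. If the cycle is tight, then $(x,x)\in W$. So the coefficient of $\Delta_i$ in $\phi_*E$ is at least the number of tight cycles, and
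$$\frac N{2(t\ell)^6}\le E\cdot A^{n-1}=d^{n-1}E\cdot H^{n-1}\le Cd^{n-1}(t\ell)^4.$$
By (\ref{Nd}) we get $d\le C(t\ell)^{10}$, and the result follows.
\eop

\section{Proof of Theorem~\ref{collision}}

\subsection{Moving the branch divisor}

Our analytic estimates will depend on $\Delta$. So we first move $\Delta$ into one of finitely many positions.

\begin{lemma}\label{move}
There is a finite set of reduced divisors on $Y$ with the following property. Let $\phi$ be a polarized cover with $\deg\Delta\le r$. Then there are a divisor $\Delta'$ in the set, a smooth projective variety $X'$ and a generically finite morphism $\phi':X'\to Y$ such that
\begin{enumerate}
\item $\phi'$ is a covering map over $Y\setminus\Delta'$, with the same monodromy permutation group as $\phi$;
\item for each integer $b>n$ there is a line bundle $L_b$ on $X'$ with
$$h^0(L_b)\ge\binom{b-1}n,\qquad L_b\cdot(\phi'^*B)^{n-1}\le Cb\,d^{n-1}.$$
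\end{enumerate}
\end{lemma}

\pf
The reduced divisors of degree at most $r$ form a bounded family. By resolution of singularities, generic smoothness and Noetherian induction, they occur as fibres of finitely many families $\mathcal D\subset Y\times T$ of the following kind. The base $T$ is smooth and connected. There is a projective birational morphism $\mathcal Y\to Y\times T$ that is an isomorphism away from $\mathcal D$. The variety $\mathcal Y$ is smooth over $T$, and the preimage $\mathcal E$ of $\mathcal D$ has simple normal crossings relative to $T$. Choose a point $\tau_0$ in each $T$. The divisors $\mathcal D_{\tau_0}$ form our finite set.

Suppose that $\Delta=\mathcal D_{\tau_1}$. Replace $T$ by a contractible open subset containing $\tau_0$ and $\tau_1$. The pair $(\mathcal Y,\mathcal E)$ is now topologically a product over $T$. So the covering of $Y\setminus\Delta$ extends to a covering of $\mathcal Y\setminus\mathcal E$, which has the same monodromy group on each fibre. By the theorem of Grauert and Remmert it extends further to a finite normal cover of $\mathcal Y$. Locally the pair $(\mathcal Y,\mathcal E)$ is analytically a product with the base, and therefore so is this cover. Canonical resolution \cite{BM} commutes with local isomorphisms and with products by manifolds. It gives a smooth proper family of projective varieties $X_\tau$, with morphisms $X_\tau\to Y$. Put $X'=X_{\tau_0}$. Then 1 holds.

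Let $A_\tau$ be the pullback of $B$ to $X_\tau$. There is a birational morphism $X_{\tau_1}\to X$. Pull $c_1(H)$ back along it and transport the result to a class in $H^2(X_\tau,\mathbb Z)$. Rationally this class is $c_1(A_\tau)/d$. So it has type $(1,1)$, and it is the Chern class of a line bundle $H_\tau$ that is nef and big. By Kawamata--Viehweg vanishing,
$$h^0(K_{X_\tau}+bH_\tau)=\chi(K_{X_\tau}+bH_\tau).$$
By Riemann--Roch this number does not depend on $\tau$. Neither does the intersection number $(K_{X_\tau}+bH_\tau)\cdot A_\tau^{n-1}$.

Put $L_b=K_{X'}+bH_{\tau_0}$ and compute both numbers at $\tau_1$. The first is $h^0(X,K_X+bH)$. Pulling back forms along a finite linear projection $X\to\PP^n$ shows that it is at least $h^0(\PP^n,\mathcal O(b-n-1))=\binom{b-1}n$. The second is $(K_X+bH)\cdot A^{n-1}$, which is at most $Cb\,d^{n-1}$ by (\ref{canonical}).
\eop

For each $\Delta'$ in the finite set, choose a base point $y_0\notin\Delta'$ and a finite symmetric generating set $S$ of $\Gamma=\pi_1(Y\setminus\Delta',y_0)$. These are the pairs in Theorem~\ref{collision}. From now on $\Omega=\phi'^{-1}(y_0)$.

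\subsection{Balanced maps}

We give the Hermitian $m\times m$ matrices the inner product $\langle P,Q\rangle=\tr(PQ)$.

\begin{lemma}\label{balanced}
Let $b>n$ and $m=h^0(L_b)$. There are positive semidefinite $m\times m$ matrices $P_\omega$ of trace $1$, indexed by $\omega\in\Omega$, such that
\begin{enumerate}
\item $\sum_\omega P_\omega=(N/m)I$;
\item $\sum_\omega(1-\|P_\omega\|^2)\le CNb/d$;
\item $\sum_\omega\|P_{\omega s}-P_\omega\|^2\le CNb/d$ for every $s\in S$.
\end{enumerate}
\end{lemma}

\pf
Fix a K\"ahler form $\theta$ on $Y$ in the class of $B$, and give $X^\circ=\phi'^{-1}(Y\setminus\Delta')$ the pulled back metric. By a ball we mean a coordinate ball that is relatively compact in a chart of $Y\setminus\Delta'$. Fix a ball $U$ around $y_0$, and let $U_\omega$ be its lift through $\omega$.

A basis $z=(z_1,\dots,z_m)^{T}$ of $H^0(L_b)$ defines a rational map from $X'$ to $\PP^{m-1}$. We regard it as the matrix valued function $\psi=zz^*/|z|^2$, whose values have trace $1$ and norm $1$. The zero set of a nonzero section has measure zero. So the image of the volume measure on $\phi'^{-1}(U)$ gives no mass to any hyperplane. Every such measure can be moved by an element of $SL_m(\CC)$ so that the mean of $zz^*/|z|^2$ is $I/m$ \cite{BLY}. Choose the basis in this way, and let $P_\omega$ be the mean of $\psi$ on $U_\omega$. Then 1 holds.

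Since $\psi$ is holomorphic as a map to $\PP^{m-1}$, its energy density is a multiple, depending only on $n$, of $\psi^*\theta_{FS}\wedge\phi'^*\theta^{n-1}$. Here $\theta_{FS}$ is the Fubini--Study form. The integral of this form is the intersection number of $(\phi'^*B)^{n-1}$ with the moving part of $|L_b|$. As $\phi'^*B$ is nef, Lemma~\ref{move} and (\ref{Nd}) give
\begin{equation}\label{energy}
\int_{X^\circ}|d\psi|^2\le Cb\,d^{n-1}\le CNb/d.
\end{equation}
The function $\psi$ is bounded, and it is smooth outside an analytic set of codimension at least $2$. So it lies in the Sobolev space $W^{1,2}$ on every lifted ball.

We apply the Poincar\'e inequality to each entry of $\psi$; the constant then does not depend on $m$. The mean of $\|\psi-P_\omega\|^2$ on $U_\omega$ equals $1-\|P_\omega\|^2$, and it is at most $C\int_{U_\omega}|d\psi|^2$. Summing over $\omega$ gives 2.

For each $s\in S$, fix a chain of overlapping balls that runs from $U$ to $U$ along a loop representing $s$. The lift of the chain that starts at $U_\omega$ ends at $U_{\omega s}$. By the Poincar\'e inequality, the squared distance between the means of $\psi$ on two consecutive lifted balls is at most $C$ times the energy on their union. The $N$ lifts of any one ball are disjoint. So summing over the chain and over $\omega$, and using (\ref{energy}), gives 3.
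\eop

\subsection{Completion of the proof}

Let $\nu$ be a probability measure on the elements of length at most $R$. Put
$$p(\omega,\omega')=\nu\{g:\omega g=\omega'\},\qquad Q=\frac1N\sum_{\omega,\omega'}p(\omega,\omega')^2.$$
Then $Q$ is the left side of the Collision Condition. By the Cauchy--Schwarz inequality $Q\ge1/N$.

Let $b=\lfloor\eta d/R^2\rfloor$, where $\eta>0$ is a small constant chosen below. If $b<2n$, then $d\le CR^2$, so $Q\ge1/N\ge C^{-1}R^{-2n}$.

Suppose that $b\ge2n$, and take the matrices of Lemma~\ref{balanced}. If $g$ has length at most $R$, then part 3 and the triangle inequality give $\sum_\omega\|P_{\omega g}-P_\omega\|^2\le CR^2Nb/d$. Together with part 2, this yields
$$\sum_\omega\langle P_\omega,P_{\omega g}\rangle=\sum_\omega\|P_\omega\|^2-\frac12\sum_\omega\|P_{\omega g}-P_\omega\|^2\ge N-C\eta N.$$
Choose $\eta$ so that the right side is at least $N/2$.

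The numbers $\langle P_\omega,P_{\omega'}\rangle$ lie in $[0,1]$, and by part 1 their sum is $N^2/m$. So the sum of their squares is at most $N^2/m$. Averaging over $g$ and applying Cauchy--Schwarz, we obtain
$$\frac N2\le\sum_{\omega,\omega'}p(\omega,\omega')\langle P_\omega,P_{\omega'}\rangle\le(NQ)^{1/2}\Bigl(\frac{N^2}m\Bigr)^{1/2}.$$
Thus $Q\ge m/4N$. Finally $m\ge\binom{b-1}n\ge C^{-1}(d/R^2)^n\ge C^{-1}NR^{-2n}$. This proves Theorem~\ref{collision}.

\section{Proof of Theorem~\ref{groups}}

\subsection{Notation and preliminary results}

For an element $x$ of a classical group, let $v(x)$ be the codimension of the largest eigenspace of a lift of $x$ on the natural module, with scalars extended to an algebraic closure. Besides Fact~\ref{LS} we need the following known results.

\begin{fact}\label{known}
\begin{enumerate}
\item {\rm(Gromov \cite{Gr})} A finitely generated group of polynomial growth has a nilpotent normal subgroup of finite index. In particular it is finitely presented.
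\item {\rm(Larsen--Shalev--Tiep \cite[Theorem 1.2.1]{LST})} If $\chi$ is a nontrivial irreducible character of a quasisimple classical group over $\F_q$, then $|\chi(x)|/\chi(1)\le q^{-\sqrt{v(x)}/481}$.
\item {\rm(Roichman \cite{Ro})} There are constants $\beta>0$ and $\rho<1$ such that, for $\ell>4$, for $x\in S_\ell$, and for every partition $\lambda$ of $\ell$,
$$|\chi^\lambda(x)|/\chi^\lambda(1)\le\max(\lambda_1/\ell,\ \lambda_1'/\ell,\ \rho)^{\beta|\supp x|}.$$
\item {\rm(\cite[Section 5.2]{DM})} For fixed $a$ and large $\ell$, a faithful primitive action of $A_\ell$ or $S_\ell$ of degree at most $\ell^a$ is the action on $k$-sets, with $k$ bounded in terms of $a$.
\item {\rm(See \cite{LP})} Let $\Gamma$ act transitively on $z$ points. After $m$ steps of the lazy random walk defined by $S$, every transition probability is at most $C(m^{-1/2}+z^{-1})$, and differs from $1/z$ by at most $\exp(-m/Cz^2)$. Here $C$ depends only on $|S|$.
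\end{enumerate}
\end{fact}

Let $G$ be a primitive group that is not affine. Its socle $M=T_1\times\dots\times T_t$ is a power of a nonabelian simple group $T$. It is transitive and $C_G(M)=1$. Each orbit of $G$ on the factors has length at least $t/2$. By the Aschbacher--O'Nan--Scott theorem \cite[Chapter 4]{DM}, $G$ is of one of two types.
\begin{itemize}
\item[(P)] $G\le L\wr S_t$ acts on $\Omega=\Sigma^t$, where $L$ is primitive on $\Sigma$ with socle $T$. We allow $t=1$.
\item[(D)] A point stabilizer in $M$ is trivial, or is a product of full diagonal subgroups over a partition of the factors into parts of size at least $2$.
\end{itemize}

\begin{definition}
The {\em weight} $w_i(g)$ of $g\in G$ at $i$ is $1$ if $g$ does not normalize $T_i$. Suppose that $g$ normalizes $T_i$. In type (P), $w_i(g)$ is the proportion of points of $\Sigma$ moved by the $i$th component of $g$. In type (D), $w_i(g)$ is $0$ if $g$ centralizes $T_i$, and $1$ otherwise. Put $w(g)=\sum_iw_i(g)$.
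\end{definition}

\begin{lemma}\label{weights}
We have $\fpr(g)\le\exp(-w(g)/10)$. In type (D) we also have $\fpr(g)\le(\mu^{-1}+\mu^{-1/2})^{w(g)/4}$, where $\mu\ge5$ is the least index of a proper subgroup of $T$.
\end{lemma}

\pf
In type (P), a coordinate fixed by $g$ contributes a factor $1-w_i(g)$ to $\fpr(g)$. A cycle of $j\ge2$ coordinates contributes at most $|\Sigma|^{1-j}\le5^{-j/2}$. This proves the first bound.

In type (D) the second bound implies the first. If $x\in M$ has $j$ nontrivial components, then $\fpr(x)\le\mu^{-j/2}$. Indeed, $\fpr(x)$ is the probability that a random $M$-conjugate of $x$ lies in the point stabilizer. In a diagonal subgroup one component determines the others, and nontrivial classes of $T$ have size at least $\mu$.

Let $h\in M$ be uniformly random. Since $M$ is transitive, the mean proportion of points fixed by both $g$ and $g^h$ is $\fpr(g)^2$. These points are fixed by $x=g^{-1}g^h\in M$. Select each index $i$ that is fixed by $g$ and has $w_i(g)=1$, and all but one index in each nontrivial cycle of $g$ on the factors. At least $w(g)/2$ indices are selected. The corresponding components of $x$ are independent, and each is trivial with probability at most $1/\mu$. So the mean of $\fpr(x)$ is at most $(\mu^{-1}+\mu^{-1/2})^{w(g)/2}$.
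\eop

\subsection{Initial reductions}

Suppose that Theorem~\ref{groups} is false. Then there is a sequence of primitive actions of $\Gamma$, all satisfying Collision Condition $(\eps,D)$, whose images $G$ have the following properties.
\begin{enumerate}
\item The degree $N$ tends to infinity.
\item If the groups are affine, the order of a point stabilizer tends to infinity.
\item If they are Cameron groups, $kt$ tends to infinity.
\end{enumerate}
We omit the index of the sequence and pass to subsequences freely. The words ``bounded'' and ``eventually'' and the symbol $o(1)$ refer to this sequence. From now on $C$ denotes a constant that may depend on the sequence, but not on its terms.

\begin{lemma}\label{witness}
Consider any sequence of actions of a finitely generated group that satisfy a fixed Collision Condition. After passing to a subsequence, one of the following holds.
\begin{enumerate}
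\item The images have nilpotent normal subgroups of bounded index.
\item Some fixed element $s$ acts nontrivially in every term, and $\fpr(s)$ is bounded away from $0$.
\end{enumerate}
\end{lemma}

\pf
Call the group $\Gamma$. By a diagonal argument we may assume that, for each $g\in\Gamma$, the ratio $\fpr(g)$ converges and $g$ is either eventually trivial or eventually nontrivial. Let $K$ be the normal subgroup of eventually trivial elements. If 2 fails, then $\fpr(g)\to0$ for all $g\notin K$.

Let $\nu$ be uniform on a set of representatives, of length at most $R$, for the ball of radius $R$ in $\Gamma/K$. In the limit, the Collision Condition says that this ball has at most $R^D/\eps$ elements. By Gromov's theorem, $\Gamma/K$ is virtually nilpotent and finitely presented. So $K$ is the normal closure of a finite set, and the actions eventually factor through $\Gamma/K$. This gives 1.
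\eop

A primitive group with a nontrivial nilpotent normal subgroup is affine, and that subgroup is its socle. So the first alternative is impossible for our sequence. {\it We fix $s\in\Gamma$ that acts nontrivially, with $\fpr(s)$ bounded away from $0$.}

Given elements $s_1,\dots,s_u$ and $I\subseteq\{1,\dots,u\}$, let $g_I$ be the product of the $s_a$ with $a\in I$, in increasing order. Most of our contradictions come from the next lemma.

\begin{lemma}\label{cube}
In a sequence of actions satisfying a fixed Collision Condition, there is no constant $C$ with the following property. For each fixed $u\ge2$ there are eventually elements $s_1,\dots,s_u$ of length at most $u^C$ such that, for all $I$ and $J$,
$$\fpr(g_Ig_J^{-1})\le2^{-\sqrt{|I\sd J|}/C}+o(1).$$
\end{lemma}

\pf
If $I$ and $J$ are uniformly random, then $|I\sd J|\ge u/4$ with probability at least $1-\exp(-u/8)$. The Collision Condition with $R=u^{C+1}$ would give
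$$\eps u^{-(C+1)D}\le\exp(-u/8)+2^{-\sqrt u/2C}.$$
This is false for large $u$.
\eop

\subsection{Affine and classical groups}

\begin{lemma}\label{linear}
Let a group with symmetric generating set $S$ act irreducibly on a vector space $V$ over $\F_q$, and let $x\in GL(V)$ have $\rk(x-1)=j\ge1$. There is a constant $C=C(q,j)$ with the following property. If $u\ge2$ and $\dim V>u^C$, then there are conjugates $s_1,\dots,s_u$ of $x$, by words of length at most $u^C$, such that $\rk(g_I-g_J)\ge|I\sd J|$ for all $I$ and $J$.
\end{lemma}

\pf
We first prove a separation statement. Let $W\subset V$ and $W'\subset V^*$ be subspaces of dimension at most $m$, where $m\ge2$. Let $v_1,\dots,v_a$ be nonzero vectors, each in $V$ or in $V^*$, and suppose that $\dim V>m^{3^a}$. Then some word of length at most $m^{3^a}$ carries every $v_i$ outside $W$ or $W'$, as appropriate.

We use induction on $a$, the case $a=0$ being trivial. Say $v_a\in V$. Intersect the subspaces $Wh^{-1}$ over all words $h$ of length at most $i$. By irreducibility, this intersection decreases strictly with $i$ until it is zero. So there is a set $\mathcal H$ of at most $m+1$ words, each of length at most $m$, with $\bigcap_{h\in\mathcal H}Wh^{-1}=0$. The subspaces $\sum_{h\in\mathcal H}Wh^{-1}$ and $\sum_{h\in\mathcal H}W'h^{-1}$ have dimension at most $m^3$. By induction some word $h'$ carries $v_1,\dots,v_{a-1}$ outside them. Choose $h\in\mathcal H$ with $v_ah'h\notin W$. Then $h'h$ works for all the $v_i$. The word built in this way has length at most $m+m^3+\dots+m^{3^{a-1}}\le m^{3^a}$.

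Now let $U\subset V$ be the image of $x-1$, and let $U'\subset V^*$ be the annihilator of its kernel. Apply the separation statement $u$ times, with $m=uj$, to the set of all nonzero vectors of $U$ and $U'$. We obtain words $h_1,\dots,h_u$ of length at most $u^C$ for which the sums $\sum Uh_a$ and $\sum U'h_a$ are both direct. Put $s_a=x^{h_a}$.

Write $s_a=1+\alpha_a\gamma_a$ with $\alpha_a:V\to\F_q^j$ and $\gamma_a:\F_q^j\to V$, composing from left to right. The $\alpha_a$ combine to a surjection $\alpha:V\to\F_q^{ju}$, and the $\gamma_a$ combine to an injection $\gamma:\F_q^{ju}\to V$. Expanding the product gives $g_I=1+\alpha Z_I\gamma$. Here $Z_I$ is block triangular, and its $a$th diagonal block is the identity for $a\in I$ and zero otherwise. Hence $\rk(g_I-g_J)=\rk(Z_I-Z_J)\ge j|I\sd J|$.
\eop

\begin{prop}\label{affine}
The groups $G$ are not affine.
\end{prop}

\pf
Suppose that $\Omega=V$ is a vector space over $\F_p$, and let $\bar g$ be the linear part of $g$. Then $\fpr(g)$ is $0$ or $p^{-\rk(\bar g-1)}$. So $\bar s\ne1$, and both $p$ and $\rk(\bar s-1)$ are bounded. It follows that $\dim V\to\infty$. Primitivity means that $V$ is irreducible. So Lemma~\ref{linear} gives conjugates of $s$ with $\fpr(g_Ig_J^{-1})\le2^{-|I\sd J|}$. This contradicts Lemma~\ref{cube}.
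\eop

\begin{prop}\label{lie}
The groups $G$ are not of type (P) with $t$ bounded and $T$ of Lie type.
\end{prop}

\pf
Suppose that they are. Then $|\Sigma|\to\infty$. An element that moves a factor has fixed point ratio at most $1/|\Sigma|$, so $s$ lies in $L^t$. By Fact~\ref{LS}.2 the field of $T$ is bounded. Hence $T$ is classical and the dimension of its natural module $V$ tends to infinity. Also $|{\rm Out}(T)|$ is bounded, and therefore so is $|G:M|$.

A finitely generated group has only finitely many subgroups of each finite index. So we may assume that the preimage $\Gamma'$ of $M$ is the same for all terms. Fix a finite symmetric generating set of $\Gamma'$. The action of $\Gamma'$ on the first coordinate $\Sigma$ has image $T$, and its fixed point ratios are at least those on $\Omega$. So these actions satisfy a fixed Collision Condition. For the rest of the proof, fixed point ratios refer to $\Sigma$.

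By Lemma~\ref{witness}, some fixed $s'\in\Gamma'$ has nontrivial image in $T$ with $\fpr(s')$ bounded away from $0$. Since $T$ is transitive on $\Sigma$, Fact~\ref{known}.2 gives
\begin{equation}\label{support}
\fpr(x)\le|\Sigma|^{-1}+2^{-\sqrt{v(x)}/481}\qquad(x\in T).
\end{equation}
So $v(s')$ is bounded. The largest eigenspace of a lift of $s'$ has more than half the dimension, so its eigenvalue lies in the field of $V$. After scaling, we get a lift $x\in GL(V)$ with $\rk(x-1)$ positive and bounded.

Lifts of the generators of $\Gamma'$ generate an irreducible group, so Lemma~\ref{linear} applies to $x$. For fixed $u$ the ranks of the $g_I-g_J$ are bounded. Hence eventually $v(g_Ig_J^{-1})=\rk(g_I-g_J)\ge|I\sd J|$. Now (\ref{support}) contradicts Lemma~\ref{cube}.
\eop

\subsection{Groups with many components}

From now on $G$ is not affine. By Lemma~\ref{weights}, $w(s)$ is bounded.

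\begin{prop}\label{many}
If $t\to\infty$, then $\max_iw_i(s)\to0$.
\end{prop}

\pf
Suppose instead that $\max_iw_i(s)\ge\eta>0$ along a subsequence. Fix $u\ge2$ and put $Z=\{i:w_i(s)>\eta/8u\}$. Then $|Z|\le Cu$. The set $Z$ contains every index moved by $s$, so it is $s$-invariant.

We choose words $h_1,\dots,h_u$ in turn so that the sets $Zh_a$ are disjoint. At each stage there are at most $Cu^2$ indices to avoid. By Fact~\ref{known}.5, a lazy random word of length $m$ fails with probability at most $Cu^3(m^{-1/2}+2/t)$. So eventually we can take words of length at most $Cu^6$. Put $s_a=s^{h_a}$.

Let $a\in I\sd J$. The element $g_Ig_J^{-1}$ is a product of at most $2u$ factors $s_b^{\pm1}$, and exactly one of them has $b=a$. The other factors fix each index in $Zh_a$ and have weight at most $\eta/8u$ there. So $g_Ig_J^{-1}$ has weight at least $\eta/2$ at some index in $Zh_a$. Therefore $w(g_Ig_J^{-1})\ge\eta|I\sd J|/2$. By Lemma~\ref{weights}, this contradicts Lemma~\ref{cube}.
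\eop

\subsection{Alternating groups}

In this subsection $G$ is of type (P), with $T=A_\ell$ and $\ell\to\infty$. Then $G\le S_\ell\wr S_t$ also acts on $t\ell$ {\it letters}, which form $t$ blocks of size $\ell$. Supports refer to this action. As in Proposition~\ref{lie}, $s\in S_\ell^t$. Let $a_i$ be the proportion of letters in block $i$ that are moved by $s$.

We claim that
\begin{equation}\label{letters}
a_i\le3w_i(s).
\end{equation}
If $\Sigma$ is not a set of $k$-sets, this follows from Fact~\ref{LS}.1. If it is, pick a random $k$-set and a random letter $x$ in it. The letter $xs$ lies outside the set with probability $a_i(\ell-k)/(\ell-1)\ge a_i/2$, and (\ref{letters}) follows. In particular $|\supp s|\le C\ell$.

\begin{lemma}\label{diameter}
If $\max_ia_i\to0$, then every element of $M$ is the image of a word of length at most $(t\ell)^C$.
\end{lemma}

\pf
Let $1\ne g\in G\cap S_\ell^t$ move $m$ letters in all, and at most $a\ell$ letters in each block, where $a\le1/24$. Choose $x\in\supp g$, put $y=xg$, and choose $y'\notin\supp g$ in the same block.

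Let $h$ be uniformly random among the elements of $G$ with $xh=x$ and $yh=y'$. Such elements exist because $M\le G$. For the same reason, if $z\ne x,y$ and the block of $zh$ is given, then $zh$ is uniform among the letters of that block other than $x$ and $y'$. So $zh\in\supp g$ with probability at most $a\ell/(\ell-2)$.

This computation involves only the action on triples of letters. By Fact~\ref{known}.5, a lazy random word of length $(t\ell)^C$ is equidistributed on every orbit of triples, up to an error that is exponentially small in $t\ell$. The event on which we condition has probability at least $(t\ell)^{-2}$. So there is a word $h$ of length at most $(t\ell)^C$ with
$$xh=x,\qquad yh=y',\qquad|\supp g\cap\supp g^h|\le2+2am.$$
The element $g^h$ sends $x$ to $y'$. So it does not preserve $\supp g$, and $g'=[g,g^h]$ is nontrivial. A commutator of two permutations moves at most three times as many letters as their supports have in common. Hence $g'\in G\cap S_\ell^t$ moves at most $6+6am$ letters.

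Start with $g=s$. Then $m\le C\ell$ and $a=o(1)$, so one step gives an element that moves $o(\ell)$ letters. From then on we may take $a=1/24$, and each step replaces $m$ by at most $6+m/4$. After $O(\log\ell)$ steps we have $m\le12$. Each step multiplies the length by $4$ and adds at most $4(t\ell)^C$, so the length is still polynomial in $t\ell$.

A Schreier graph on $12$-tuples of letters has diameter at most $(t\ell)^{12}$. So we can conjugate by a word of that length to make the two supports meet in exactly one letter. The commutator is then a $3$-cycle. All $3$-cycles in $M$ are conjugate to it by words of length at most $(t\ell)^3$, and each element of $M$ is a product of at most $t\ell$ of them.
\eop

\begin{prop}\label{alt}
The groups $G$ are not of type (P) with $T=A_\ell$ and $\ell\to\infty$.
\end{prop}

\pf
We first note that $\log N/\log(t\ell)\to\infty$. Otherwise $\ell^t\le N\le(t\ell)^C$ along a subsequence, so $t$ is bounded. Fact~\ref{known}.4 then shows that $G$ is a Cameron group with $kt$ bounded, contrary to the choice of our sequence.

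Suppose that $\max_ia_i\to0$. By Lemma~\ref{diameter}, there is a measure on words of length at most $R=(t\ell)^C$ whose image is uniform on $M$. Since $M$ is transitive, the Collision Condition gives $1/N\ge\eps R^{-D}$. This contradicts the first paragraph.

So we may assume that some component $x$ of $s$ moves at least $\eta\ell$ letters, with $\eta>0$ fixed. By (\ref{letters}) and Proposition~\ref{many}, $t$ is bounded. Hence $\log|\Sigma|/\log\ell\to\infty$.

Let $\pi$ be the permutation character of $L$ on $\Sigma$, induced to $S_\ell$ if $L=A_\ell$. It is the character of a transitive action, and $\fpr(s)\le2\pi(x)/\pi(1)$. Fix an integer $m$. An irreducible character $\chi$ occurs in $\pi$ at most $\chi(1)$ times. There are boundedly many $\chi^\lambda$ with $\max(\lambda_1,\lambda_1')>\ell-m$, and each has degree at most $\ell^m$. So together they contribute $O(\ell^{2m})=o(\pi(1))$ to the degree of $\pi$. By Fact~\ref{known}.3, every other constituent eventually has $|\chi(x)|/\chi(1)\le\exp(-\beta\eta m)$. Thus $\fpr(s)\le2\exp(-\beta\eta m)+o(1)$ for every $m$. This contradicts the choice of $s$.
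\eop

\subsection{Completion of the proof}

By Proposition~\ref{affine}, the groups $G$ are not affine. We may assume that they all have the same type, and that each of $t$ and $|T|$ is either constant or tends to infinity. Since $N\to\infty$, at least one of the two tends to infinity.

Suppose that the type is (D). Then $\max_iw_i(s)=1$. If $|T|\to\infty$, then $\mu\to\infty$, and Lemma~\ref{weights} gives $\fpr(s)\to0$. If $t\to\infty$, we contradict Proposition~\ref{many}.

So the type is (P). If $|T|$ is constant, then $t\to\infty$ and $\max_iw_i(s)\ge1/|\Sigma|\ge1/|T|$. This again contradicts Proposition~\ref{many}. Hence $|T|\to\infty$. By Proposition~\ref{alt} and the classification of finite simple groups, we may assume that $T$ is of Lie type. Proposition~\ref{lie} then shows that $t\to\infty$. But $\max_iw_i(s)\ge1/3$ by Fact~\ref{LS}.1, contrary to Proposition~\ref{many}.

This proves Theorem~\ref{groups}, and with it Theorem~\ref{main}.

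\end{document}
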